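\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
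\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Resolution of singularities for twisted commutative algebras]{Resolution of singularities and finiteness theorems for twisted commutative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a finitely generated twisted commutative algebra over $\C$, with generators of arbitrary degree. We show that every ideal of $A$ is integral over a finitely generated ideal. This follows from a resolution theorem for infinite-dimensional spaces of tensors: any ideal of a free twisted commutative algebra of finite type becomes principal after finitely many weighted blow-ups in smooth centers. By an estimate in Fock space, we also show that a positively graded algebra that is smooth away from its vertex is finitely presented, and that every graded domain has a resolution with finitely presented coordinate ring.
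\end{abstract}

\maketitle

Write $\PConf^n M$ for the space of $n$ distinct labeled points in a manifold $M$. The homology of these spaces is most tractable when all $n$ are taken together, as a module over an algebra of operations. Stability theorems then come from finiteness theorems about that algebra.

Several such algebras have been used. Forgetting points gives the FI-modules of Church, Ellenberg, and Farb \cite{CEF}. When $M$ has nowhere-vanishing vector fields, Ellenberg and Wiltshire-Gordon \cite{EWG} let the path components of a little disks operad act, and they obtain polynomial characters from the fact that finitely generated modules have finite length. The higher homology of the operad gives more operations: on an open manifold, one can bring in from infinity a cluster of $k$ points moving in nested orbits. These operations generate a \emph{twisted commutative algebra} with generators in degree $k$. Miller and Wilson \cite{MW} prove secondary stability from the noetherian property of the algebra for $k=2$. Ho \cite{Ho} treats larger $k$ under hypotheses that make the modules free.

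The central open question about these algebras is whether every finitely generated twisted commutative algebra in characteristic zero is noetherian; see \cite{SS,DES}. The published cases include algebras generated in degree one \cite{Segre} and certain algebras generated in degree two \cite{NSS1,NSS2}. The statement fails in characteristic two \cite{Ganapathy}. In arbitrary degree, the known chain conditions see only the radical of an ideal. Draisma \cite{Draisma} proves topological noetherianity, and Snowden \cite{Spectrum} extends it to the equivariant prime spectrum. The geometry of the resulting infinite-dimensional varieties is developed in \cite{BDES}, and their singular loci are studied in \cite{CDD}.

In this paper we go past the radical, with no restriction on the degree. We prove resolution of singularities for these varieties, and deduce the noetherian property up to integral closure. We then prove finite presentation exactly, first for smooth projective varieties and then for a resolution of any projective variety.

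We work over $\C$. A \textbf{polynomial functor} is a functor on finite-dimensional super vector spaces of the form
$$M(V)=\bigoplus_{n\ge0}\big(M[n]\otimes V^{\otimes n}\big)_{S_n},$$
where $M[n]$ is a super representation of $S_n$. The $n^{th}$ summand has \emph{degree} $n$, and $M$ is \emph{finite} if $\bigoplus_n M[n]$ is finite-dimensional. Polynomial functors form a semisimple symmetric monoidal category. An \textbf{algebra} will mean a commutative algebra in this category; this includes twisted commutative and twisted skew-commutative algebras. Ideals and modules are taken in the same category. An algebra is \emph{finitely generated} if it is a quotient of $\Sym(P)$ with $P$ finite. A proper ideal $\fp$ is \emph{prime}, and the quotient by it is a \emph{domain}, if a product of two ideals lies in $\fp$ only when one of them does. For a super vector space $U$, the \emph{shift} of $M$ is $(\Sh_UM)(V)=M(U\oplus V)$.

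A \textbf{variety} is a pair $X=(A,J)$, where $A$ is a finitely generated algebra and $J$ is a finitely generated ideal. We write $X(U)$ for the complement of the zero set of $J(U)$ in $\Spec A(U)$, and a \emph{point} of $X$ is a $\C$-point of some $X(U)$. A \emph{chart} is an algebra $\cO=(\Sh_UA)[1/h]$ with $h\in J(U)$ even. It \emph{meets} $x\in X(U')$ if $h(e^*x)\neq0$ for some even linear map $e\colon U\to U'$. A \emph{cover} is a set of charts that together meet every point. A statement about ideals or modules holds \emph{on $X$} if it holds in every chart.

A \emph{coordinate system} on $\cO$ is a finite subfunctor $P=P^0\oplus P^+\subseteq\cO$, split into degree zero and positive degrees, such that
\begin{equation}\label{eq:smooth}
\mbox{$\Sym(P^0)\to\cO(0)$ is \'etale, and $\cO(0)\otimes\Sym(P^+)\to\cO$ is an isomorphism.}\tag{$\ast$}
\end{equation}
A variety is \textbf{smooth} if it has a cover by charts with coordinate systems. The system is \emph{weighted} if it comes with a decomposition $P=\bigoplus_wP_w$, where $w\in\Q_{\ge0}$. It then defines a filtration, in which $\cR_a$ is the ideal generated by the products of coordinates of total weight at least $a$.

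A \textbf{center} on a smooth variety is a family of ideals $\cR_a\subseteq A$ which, on each chart of some finite cover, either is such a filtration or consists of unit ideals. To blow it up, let $w$ run over $1$ and the positive weights that occur, and let $m$ be a common denominator. Choose finite subfunctors $E_w\subseteq\cR_w$ that generate $\cR_w$ on $X$, and set
$$A'=A[s,\,s^{-mw}E_w]\subseteq A[s^{\pm1}],\qquad J'=J\cdot\sum_w s^{-mw}E_wA'.$$
The \textbf{weighted blow-up} is $X'=(A',J')$. It is smooth, with local coordinates $s$ and $s^{-mw}P_w$. The grading by powers of $s$ gives an action of $\Gm$ with finite stabilizers, and the quotient by this action is the weighted blow-up in the usual sense. We keep the torus instead of dividing by it.

\begin{thm}\label{thm:main}
Let $X=(A,J)$ be a smooth variety, and let $I\subseteq A$ be any ideal. There is a finite sequence of weighted blow-ups
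$$X_r\to\cdots\to X_1\to X_0=X,$$
each center satisfying $I\subseteq\cR_1$ on the variety being blown up, such that $I$ generates the principal ideal $(s_1^{m_1}\cdots s_r^{m_r})$ on $X_r$. If $I$ is prime and does not contain $J$, then its strict transform in some $X_j$ defines a smooth nonempty variety. If $A$ is multigraded and $I$ and $J$ are homogeneous, then the centers are homogeneous.
\end{thm}

The ideal $I$ is not assumed to be finitely generated, and so the theorem has consequences for chains of ideals. Say that $I$ is \emph{integral} over $I_0\subseteq I$ if, for every finitely generated ideal $K\subseteq I$, there is an $n$ with $(I_0+K)^{n+1}=I_0(I_0+K)^n$. An ideal is \emph{integrally closed} if no larger ideal is integral over it.

\begin{cor}\label{cor:integral}
Every ideal in a finitely generated algebra is integral over a finitely generated ideal. In particular, integrally closed ideals satisfy the ascending chain condition.
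\end{cor}

\begin{rem}
Radical ideals are integrally closed. So, over $\C$, Corollary~\ref{cor:integral} contains the chain conditions of \cite{Draisma} and \cite{Spectrum}. Neither is used in the proof.
\end{rem}

The next corollary concerns ordinary varieties. It applies, for example, to each component of the closure of the forms of bounded strength, or of the tensors of bounded partition rank.

\begin{cor}\label{cor:classical}
Let $P$ be a finite direct sum of Schur functors, and let $Z_n\subseteq P(\C^n)^*$ be irreducible closed subvarieties compatible with pullback along all linear maps. There is a number $r$ such that, for all large $n$, the variety $Z_n$ has a $\GL_n$-equivariant embedded resolution by at most $r$ stack-theoretic weighted blow-ups in smooth centers.
\end{cor}

Our second theorem gives exact finite generation. Let $A=\Sym(P)$, with $P$ finite, be graded by $\Z^r$, and suppose that the multidegrees occurring in $P$ lie in an open half-space. For nonzero $\chi\in\Z^r$, let $X^\chi$ be the variety of points at which some element of multidegree $k\chi$, with $k>0$, does not vanish.

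\begin{thm}\label{thm:fp}
Let $I\subseteq A$ be a homogeneous ideal such that $A/I$ is smooth on $X^\chi$. Then there is a finitely generated homogeneous ideal $I_0\subseteq I$ with $(I_0)_{k\chi}=I_{k\ch i}$\label{dummy} for all $k$. In particular, a finitely generated, positively graded algebra that is smooth away from its vertex is finitely presented.
\end{thm}

\begin{cor}\label{cor:model}
Let $R$ be a graded domain with $R_0=\C$, generated by a nonzero finite functor $R_1$. Then $R$ has a finitely presented graded subalgebra $R'$ that is a homogeneous coordinate ring for the resolution of $\Proj R$ given by Theorem~\ref{thm:main}. That is, for every $U$, the superscheme $\Proj R'(U)$ is the quotient of the smooth strict transform by the torus.
\end{cor}

\begin{rem}
The noetherianity conjecture predicts that $R$ itself is finitely presented. We do not prove this, and we do not claim a new stability theorem for configuration spaces. The ring $R$ corresponds to a line bundle on the resolution that is only semiample, and our estimate needs an ample one.
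\end{rem}

\section{Points and charts}\label{sec:charts}

After two preliminary lemmas, we deduce the corollaries from the theorems. Theorem~\ref{thm:main} is proved in \S\ref{sec:main}, and Theorem~\ref{thm:fp} in \S\ref{sec:fp}.

We identify a point $x\in X(U')$ with its pullback along the projection $U'\oplus U\to U'$. Suppose that a chart $\cO$ meets $x$ by way of $e\colon U\to U'$. The pullback of $x$ along $(1,e)\colon U'\oplus U\to U'$ is conjugate to $x$ under an even automorphism of $U'\oplus U$. It is a \emph{point of the chart} $\Sh_{U'}\cO$, by which we mean a maximal ideal of the degree zero part. So local questions may be answered at the points of the shifts of the charts in any one cover. Shifts of coordinate systems are coordinate systems.

\begin{lem}[Snowden {\cite[\S3]{Spectrum}}]\label{lem:nil}
Let $E$ be a finite subfunctor of an algebra. If every element of $E(U)$ is nilpotent for every super vector space $U$, then $E^t=0$ for some $t$.
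\end{lem}

The reference treats algebras in which every $A[n]$ is even. The general case follows by applying it to the even summand of $E^2$. Odd $U$ cannot be omitted, as the example $\bigoplus_n\bigwedge^{2n}V$ shows. This is why we work with superschemes throughout.

\begin{lem}\label{lem:compact}
Let $X=(A,J)$ be a variety, and let $M$ be an $A$-module.
\begin{enumerate}[(a)]
\item Every cover of $X$ has a finite subcover.
\item If $g\in M[n]$ vanishes in each chart of a cover, then $J^tg=0$ for some $t$. So $g$ vanishes on $X$.
\item If $M$ is finitely generated on each chart of a cover, then some finitely generated submodule equals $M$ on $X$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Suppose $J$ is generated in degrees at most $n$, and put $U=\C^{n|n}$. Every point of $X$ pulls back to a point of $X(U)$ along some linear map, so it is enough to meet the points of $X(U)$. Each chart meets an open subset of this noetherian space.

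(b) Let $\fa$ be the annihilator of $g$. For each chart $(\Sh_UA)[1/h]$ of the cover, a power of $h$ lies in $\fa(U)$. So $\fa$ vanishes at no point of $X$. By the Nullstellensatz, each element of each $J(U)$ is nilpotent modulo $\fa(U)$. Now apply Lemma~\ref{lem:nil}.

(c) Take a finite subcover and a finitely generated submodule containing numerators for all the local generators. Apply (b) to the quotient.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:integral} on integral closure]
We may assume that $A=\Sym(P)$. Apply Theorem~\ref{thm:main} to the variety $(A,A)$, and write $X_j=(A_j,J_j)$. By Lemma~\ref{lem:compact}(c), some finitely generated $I_0\subseteq I$ generates the same ideal as $I$ on $X_r$.

Let $A(U)\to\Lambda$ be a homomorphism to a valuation ring with valuation $v$ and algebraically closed fraction field. We claim that $I(U)\Lambda=I_0(U)\Lambda$. Suppose the map has been extended to $A_j(U)$ so that $J_j(U)\Lambda=\Lambda$, and let $E_w$ be the generators of the next center. If all the $E_w(U)$ map to zero, then so does $I(U)$, and the claim holds. Otherwise, send $s_{j+1}$ to an element of valuation
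$$\min_w\frac{v(E_w(U))}{m_{j+1}w}.$$
This extends the map to $A_{j+1}(U)$, with $J_{j+1}(U)\Lambda=\Lambda$. If we reach $j=r$, the claim follows from the choice of $I_0$.

By the valuative criterion \cite[\S6.8]{HS}, each even element of $I(U)$ satisfies an equation of integral dependence over $I_0(U)$ modulo nilpotents. A power of that equation holds exactly. Now let $K\subseteq I$ be finitely generated, and put $I_1=I_0+K$. We have shown that the image of $Kt$ in the algebra $A[I_1t]/(I_0t)$ has nilpotent elements on every $U$. Lemma~\ref{lem:nil} gives $I_1^{n+1}=I_0I_1^n$ for some $n$.

Finally, the union of an ascending chain is integral over a finitely generated ideal, and therefore over one member of the chain. If that member is integrally closed, it equals the union.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classical} on ordinary varieties]
The ideals of the $Z_n$ form a prime ideal of $\Sym(P)$. Apply Theorem~\ref{thm:main}, and stop at the first center that contains the strict transform. The proof in \S\ref{sec:main} shows that the strict transform is then smooth.

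For large $U$, the superscheme $X_j(\C^n\oplus U)$ is smooth along $X_j(\C^n)$, and $X_j(\C^n)$ is the fixed locus of the $\Gm$ that scales $U$. The centers and the strict transform are stable under this action, so their local coordinates may be chosen homogeneous. Passing to fixed loci gives weighted blow-ups of smooth varieties in smooth centers, and a smooth strict transform. No center that we blow up contains the strict transform. This remains true on $\C^n$ for large $n$, so the resulting map to $Z_n$ is birational.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:model} on finitely presented models]
Write $R=A/\fp$ with $A=\Sym(R_1)$, and apply Theorem~\ref{thm:main} to $X_0=(A,A_{>0})$. The algebra $A_j$ is graded by $\Z^{1+j}$; we give $s_j$ last coordinate $-1$. The centers are nonempty, so the $E_w$ contain no constants. By induction, the multidegrees of the generators of $A_j$ lie in an open half-space.

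For a point $x$ of $\Spec A_j(U)$, let $C(x)$ be the cone spanned by the multidegrees of the elements that do not vanish at $x$. Only finitely many cones occur. We claim that there is a rational $\chi_j$ that is interior to $C(x)$ when $x\in X_j$, and lies outside $C(x)$ otherwise. Take $\chi_0=1$ and $\chi_{j+1}=(\chi_j,\epsilon)$ with $\epsilon>0$ small. If $x\in X_{j+1}$ lies over $\bar x$, then $C(x)$ contains $C(\bar x)\times0$ and a vector with positive last coordinate. So $\chi_{j+1}$ is interior to it. Conversely, if $C(x)$ contains $\chi_{j+1}$, then it contains $(\chi_j,0)$, because $\epsilon$ is small. So $\bar x\in X_j$. Also, some $s^{-mw}E_w$ does not vanish at $x$, so $x\in X_{j+1}$.

Let $\tilde R$ be the algebra of the smooth strict transform in $X_j$. Let $\chi$ be a positive integral multiple of $\chi_j$, and put $R'=\bigoplus_k\tilde R_{k\chi}$. This is a coordinate ring for the quotient, and setting each $s_i=1$ embeds it in $R$.

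Present $\tilde R$ as a quotient of $\Sym(\bigoplus_iP_i)$ with the $P_i$ homogeneous, and let $B$ be the sum of the parts of this algebra of multidegree $k\chi$. By Theorem~\ref{thm:fp} and Gordan's lemma, $R'$ is the quotient of $B$ by a finitely generated ideal, and $B$ is generated by a finite functor $G$. To see that $B$ is finitely presented, we argue as in \cite{Segre}, regarding the $P_i$ as independent vector spaces. The space $\mathrm{Tor}_1^{\Sym G}(B,\C)$ is a subquotient of $B\otimes G$, so it involves only Schur functors with boundedly many rows. It is therefore detected in one fixed dimension, where the Hilbert basis theorem applies.
\end{proof}

\section{The optimal center}\label{sec:center}

At each point we choose the weighted coordinates that fit the ideal most closely, following the weighted resolution algorithms of Abramovich, Temkin, and W\l odarczyk \cite{ATW} and McQuillan \cite{McQuillan}. Those algorithms terminate because the number of coordinates is bounded. Here each blow-up forces a new shift, and each shift creates new coordinates. However, a shift creates no coordinates of top degree. We therefore optimize the weights one degree at a time, starting from the top.

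\subsection{Set-up}
Let $\cO$ be an algebra with a coordinate system, let $x$ be a point of $\cO$, and let $\fm$ be the kernel of evaluation at $x$. ``Near $x$'' will mean after inverting an element of $\cO(0)$ that does not vanish at $x$. The \emph{blocks} of a weighted system $P$ are its parts $P^e_w$ of degree $e$ and weight $w$. The system is \emph{centered} at $x$ if $P_{>0}\subseteq\fm$. In that case we subtract constants to arrange that $P\subseteq\fm$.

\begin{lem}\label{lem:change}
A subfunctor of $\fm$ that maps isomorphically to $\fm/\fm^2$ is a coordinate system near $x$. Suppose that $P$ is centered at $x$, that $N$ is a summand of $P_w$ with $w>0$, and that $N'\subseteq\cR_w$ projects isomorphically to $N$ in $\fm/\fm^2\cong P$. Then replacing $N$ by $N'$ does not change the filtration near $x$.
\end{lem}
\begin{proof}
The first statement is the Jacobian criterion in degree zero, and Nakayama's lemma in positive degrees. For the second, call the new filtration $\cR'\subseteq\cR$, and localize at $x$. The associated graded algebra of $\cR$ is $(\cO/\cR_{>0})\otimes\Sym(P_{>0})$, and the initial forms of the new coordinates generate it. So $\cR_a=\cR'_a+\cR_b$ for every $b\ge a$. For large $b$ we have $\cR_b\subseteq\fm\cR_a$, so Nakayama's lemma gives $\cR_a=\cR'_a$. The finitely many containments $P_w\subseteq\cR'_w$ then hold near $x$.
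\end{proof}

\subsection{Marked ideals and profiles}
A \emph{marked ideal} $\cI$ is a decreasing family of ideals $I_a$, indexed by a finite set of positive rationals called \emph{marks}. Its \emph{support} is the set of points at which every $I_a$ vanishes. A weighted system is \emph{admissible} if $I_a\subseteq\cR_a$ for every mark $a$. An ordinary ideal is given the single mark $1$.

Order the pairs $(e,w)$ with $w>0$ by decreasing $e$, and for fixed $e$ by decreasing $w$. Fix an order on the simple functors of each degree. The \textbf{profile} of a weighted system lists the multiplicities of the simple functors in the blocks $P^e_w$, in this order. Profiles are compared lexicographically.

If two profiles first differ in degree $e$, then their shifts first differ in degree $e$, and by the same amount. So shifting preserves the order, and we may compare profiles from different charts after passing to a common $U$.

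\subsection{Tight coordinates}
Let $N$ be a summand of a coordinate system, with a chosen complement. For an ideal $\fa$, let $\partial_N\fa$ be the ideal generated by $\fa$ and its first partial derivatives along $N$. In other words, it is the smallest ideal $\mathfrak b\supseteq\fa$ such that the $N$-component of $d\colon\cO\to P\otimes\cO$ sends $\fa$ into $N\otimes\mathfrak b$. Regarding $N$ as a summand of $\Sh_UN$, we have
\begin{equation}\label{eq:shift}
\Sh_U(\partial_N\fa)=\partial_N(\Sh_U\fa).
\end{equation}
Indeed, it is enough to differentiate multilinear elements $g\in\fa[n]$. A derivative along a coordinate of degree $e$ uses up $e$ of the $n$ arguments of $g$. These arguments may be filled with fresh basis vectors of $V$, whichever vectors of $U\oplus V$ are placed in the others.

\begin{defn}\label{defn:tight}
Fix $(e,w)$ with $w>0$. The \emph{cost} of a block $P^{e'}_{w'}$ is $w'$ if $e'>e$, and $\max(w,w')$ if $e'=e$. Put
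$$D_{e,w}(\cI)=\sum\partial_{N_1}\cdots\partial_{N_t}I_a,$$
summing over all marks $a$ and all sequences, possibly empty, of blocks of degree at least $e$ whose total cost is at most $a-w$. The system $P$ is \textbf{tight in degree $e$} if $P^e_w\subseteq D_{e,w}(\cI)$ for every $w>0$. It is \textbf{tight} if it is tight in every degree.
\end{defn}

Tightness is clearly preserved by localization and by adjoining coordinates of weight zero. It is also preserved by shifts. To see this, use \eqref{eq:shift} and compare costs: for $e'\le e$,
\begin{equation}\label{eq:tightshift}
\Sh_UP^e_w\subseteq\Sh_UD_{e,w}(\cI)\subseteq D_{e,w}(\Sh_U\cI)\subseteq D_{e',w}(\Sh_U\cI).
\end{equation}

\subsection{Uniqueness}
In the next proposition, $P$ need not be admissible or centered at $x$.

\begin{prop}\label{prop:unique}
Let $P$ be tight in all degrees $e\ge e_0$. Let $Q$ be an admissible system centered at $x$, with filtration $\cR'$. Suppose that, in degrees $e\ge e_0$, the profile of $Q$ is at most that of $P$. Then the two profiles agree in these degrees, and the following hold near $x$ for all $e\ge e_0$.
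\begin{enumerate}[(a)]
\item $D_{e,w}(\cI)\subseteq\cR'_w$ for all $w>0$.
\item $Q$ can be changed, without changing $\cR'$, so that $Q^e_w=P^e_w$ for all $w>0$.
\item For all $w\ge0$, derivatives along $P^e_w$ send $\cR'_a$ into $\cR'_{a-w}$.
\end{enumerate}
\end{prop}
\begin{proof}
Go through the pairs $(e,w)$ in order; only finitely many have a nonzero block. Suppose the blocks of $P$ and $Q$ agree for all earlier pairs. Let $\partial$ be a partial derivative, in the system $P$, along a block $N$ of degree at least $e$. We claim that $\partial$ lowers the filtration $\cR'$ by at most the cost of $N$.

By the Leibniz rule, it is enough to check this on a coordinate $y$ of $Q$ with positive weight. If $y$ lies in an earlier block, then it is also a coordinate of $P$. So $\partial y=0$ unless $y$ lies in $N$, and then the weight of $y$ is at most the cost of $N$. Otherwise $\deg y\le e$. For reasons of degree, $\partial y=0$ unless $y$ and $N$ both have degree $e$. In that case $y$ has weight at most $w$, and $N$ has cost at least $w$. This proves the claim.

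Since $Q$ is admissible, we obtain (a) for this pair. By tightness, $P^e_w\subseteq\cR'_w\subseteq\fm$. In $\fm/\fm^2$, the block $P^e_w$ therefore lies in $P^e_{>w}\oplus Q^e_w$, and it is independent of $P^e_{>w}$. So it projects injectively to $Q^e_w$. By the hypothesis on profiles, the projection is an isomorphism. Lemma~\ref{lem:change} lets us replace $Q^e_w$ by $P^e_w$, and the induction continues.

Finally, (c) follows from (b), since each coordinate of $Q$ with positive weight is now either a coordinate of $P$ or of degree less than $e_0$.
\end{proof}

\subsection{Existence}

\begin{prop}\label{prop:exist}
Near each point $x$ of the support of $\cI$ there is a tight admissible system centered at $x$. Each positive weight in its top degree has the form
\begin{equation}\label{eq:weights}
(a-c)/b,
\end{equation}
where $a$ is a mark, $b$ is a positive integer, and $c$ is a sum of larger weights of that degree.
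\end{prop}
\begin{proof}
Start with any coordinates in $\fm$, and use them to expand elements of $\cO(\C^n)$ in Taylor series at $x$. We change coordinates and assign weights one simple summand at a time.

\textbf{Choosing the next weight.} Suppose that weights have been given to all coordinates of degree greater than $e$, and to a summand $Z$ of those of degree $e$. Let $Y$ be the remaining coordinates of degree $e$, and let $L$ be the coordinates of lower degree. We maintain the following condition: modulo $Y$ and $L$, every monomial in every $f\in I_a$ has weight at least $a$. At the start, this says that $x$ lies in the support.

Let $w\ge0$ be the least weight for $Y$ such that, modulo $L$ alone, every monomial in every $f\in I_a$ has weight at least $a$. Thus $w$ is either zero or the largest of certain positive numbers $(a-c)/b$, where $b\ge1$ counts the factors from $Y$ in a monomial and $c$ is the weight of its other factors. A largest one exists because only finitely many positive numerators occur. If $w=0$, give $Y$ weight zero and pass to degree $e-1$.

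\textbf{Choosing the next coordinate.} If $w>0$, take a monomial that attains the maximum, and delete one of its factors from $Y$. Let $N_1,\dots,N_t$ be the summands containing the other factors, and put $\fa=\partial_{N_1}\cdots\partial_{N_t}I_a$. These summands have total weight $a-w$. So, modulo $L$, every element of $\fa$ has weight at least $w$. In particular $\fa\subseteq\fm$.

The map $\fa\to\fm/\fm^2\to Y$ is nonzero, as we see by differentiating the chosen monomial. By semisimplicity, it is injective on some simple subfunctor $N\subseteq\fa$. Replace the image of $N$ in $Y$ by $N$ itself, give it weight $w$, and move it to $Z$. By Lemma~\ref{lem:change}, this does not change the filtration modulo $L$ in which $Y$ has weight $w$. So our condition persists, and later weights in degree $e$ are at most $w$. Formula \eqref{eq:weights} follows by looking at the first time a weight is used.

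\textbf{The result is tight.} The ideal $\fa$ was formed in an intermediate system. Later changes affect only $Y$ and $L$. They do not alter derivatives along coordinates of degree greater than $e$. An intermediate derivative in degree $e$ is an $\cO$-linear combination of final derivatives of two kinds: along the same summand of $Z$, if there is one, and along degree $e$ coordinates of weight at most $w$. The latter have cost $w$. So $N\subseteq\fa\subseteq D_{e,w}(\cI)$ in the final system.

\textbf{The result is admissible.} When degree zero is finished, $I_a\subseteq\cR_a$ holds after completion at $x$. Shrink the chart so that the smooth superscheme $\Spec(\cO/\cR_{>0})(0)$ is connected. Each $(\cO/\cR_a)[n]$ has a finite filtration by free modules over its coordinate ring, and so injects into its completion. Hence $I_a\subseteq\cR_a$.
\end{proof}

By Proposition~\ref{prop:unique}, this system has the least profile among admissible systems centered at $x$, and its filtration is the only one with that profile. We call this filtration the \textbf{optimal center} at $x$, and its profile the \textbf{profile of $x$}. They are intrinsic, so they are preserved by automorphisms of $(\cO,\cI)$. They commute with shifts by \eqref{eq:tightshift}. In particular, they are defined at every point of the support of a marked ideal on a smooth variety.

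\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $\cI$ be a marked ideal with nonempty support on a smooth variety $X=(A,J)$.

\begin{prop}\label{prop:glue}
Among the points of the support there is a least profile $p$. There is a center on $X$ that is the optimal center near each point of profile $p$, and consists of unit ideals near every other point.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:exist} and Lemma~\ref{lem:compact}, we can cover $X$ by finitely many smooth charts $\cO_\alpha=(\Sh_{U_\alpha}A)[1/h_\alpha]$ of two kinds. Either the chart misses the support, or it has a tight admissible system centered at some point. Let $p$ be the least profile of these systems. By Proposition~\ref{prop:unique}, no point has smaller profile.

Let $\cR^\alpha$ be the filtration on $\cO_\alpha$ if its profile is $p$, and the unit filtration otherwise. By Proposition~\ref{prop:unique} again, every shift of $\cR^\alpha$ has the required description near each point. So $\cR^\alpha$ and $\cR^\beta$ agree on the overlap $(\Sh_{U_\alpha\oplus U_\beta}A)[1/h_\alpha h_\beta]$. Define
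$$\cR_a=\bigcap_\beta\ker\big(A\to\cO_\beta/\cR^\beta_a\big).$$
We must show that $(\Sh_{U_\alpha}\cR_a)[1/h_\alpha]=\cR^\alpha_a$.

If $g\in\Sh_{U_\alpha}A$ lies in $\cR^\alpha_a$, then agreement on overlaps shows that some $h_\alpha^tg$ lies in every $\Sh_{U_\alpha}\cR^\beta_a$. So it lies in $\Sh_{U_\alpha}\cR_a$.

Conversely, let $g\in\Sh_{U_\alpha}\cR_a$, and let $(U',h')$ be a second copy of $(U_\alpha,h_\alpha)$. By agreement on the overlap of the two copies, a power of $h'$ kills $g$ in $\Sh_{U'}(\cO_\alpha/\cR^\alpha_a)$. It is enough to show that $h'$ is a nonzerodivisor on this module. The module is filtered by free modules over the smooth superalgebra $(\cO_\alpha/\cR^\alpha_{>0})(U')$, whose spectrum is an affine space over that of $(\cO_\alpha/\cR^\alpha_{>0})(0)$. Take a point $x$ of the latter, and pull it back along the folding map $U_\alpha\oplus U'\to U_\alpha$. The result is conjugate to $x$, so it has profile $p$. It therefore lies in the fiber over $x$, and $h'$ takes the value $h_\alpha(x)\ne0$ there. So $h'$ is not nilpotent on any component, as required.
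\end{proof}

A \emph{step} blows up this center, with $m$ divisible also by the denominators of the marks. It replaces $\cI$ by the \emph{transform} $\cI'$, where
$$I'_a=A'\cap\sum_{b\ge a}s^{-mb}I_bA'.$$
By admissibility, the intersection with $A'$ has no effect on $X'$. The center is intrinsic, so it is homogeneous for any grading that preserves $J$ and $\cI$; we choose the $E_w$ homogeneous too. We also allow \emph{idle steps}, which merely adjoin $s^{\pm1}$. A \emph{run} is a sequence of steps and idle steps.

\begin{lem}\label{lem:increase}
After a step, each point of the support of $\cI'$ has profile greater than $p$, and at least as great as the profile of its image in $X$.
\end{lem}
\begin{proof}
Away from the center, the step only adjoins $s^{\pm1}$. Near the center, let $P$ be a tight admissible system of profile $p$. The algebra $\cO[s,s^{-mw}P_w]$ has coordinates $P'_w=s^{-mw}P_w$, together with $s$ in weight zero.

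This system is tight for $\cI'$. Indeed, let $f\in I_a$, and let $\partial^\gamma$ be an iterated derivative along coordinates of total weight $c\le a-w$. Writing $\partial'^\gamma$ for the corresponding derivative in the new system, we have
\begin{equation}\label{eq:transform}
s^{-mw}\,\partial^\gamma f=s^{m(a-c-w)}\,\partial'^\gamma(s^{-ma}f).
\end{equation}
Weight is at most cost, so $s^{-mw}D_{e,w}(\cI)\subseteq D_{e,w}(\cI')$.

By Proposition~\ref{prop:unique}, every point of the support has profile at least $p$, with equality only where $P'_{>0}$ vanishes. Those points do not belong to $X'$.
\end{proof}

The set of all profiles has infinite increasing sequences, so termination needs a separate argument.

\begin{thm}\label{thm:terminate}
Every run has only finitely many steps that are not idle.
\end{thm}
\begin{proof}
Suppose that $X$ is covered by charts with coordinates of degree at most $d$. The same is then true of each later variety $X_j$. We induct on $d$. Assume that there are infinitely many centers. Their profiles increase strictly, by Lemma~\ref{lem:increase}.

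\textbf{The top degree stabilizes.} The degree $d$ parts of these profiles involve a bounded number of simple summands. For $d>0$, this holds because neither shifts nor blow-ups add coordinates of degree $d$. For $d=0$, the first $j$ steps add $j$ even coordinates. But the center in $X_j$ is stable under $\Gm^j$, which acts with finite stabilizers, so its codimension is bounded.

Once the larger weights are fixed, the positive numbers \eqref{eq:weights} contain no infinite increasing sequence. So the degree $d$ part of the profile is eventually constant, say equal to $\pi$. If $d=0$, this is a contradiction. Suppose from now on that $d>0$, and discard the steps before the value $\pi$ is reached.

Cover $X$ as in Proposition~\ref{prop:glue}. Infinitely many centers meet the preimage of one chart $\cO$. We replace $X$ by this chart, and treat as idle the steps whose centers miss it. The tight system $P$ on $\cO$ has degree $d$ profile at least $\pi$, by minimality, and at most $\pi$, by Lemma~\ref{lem:increase}. Put $Z=P^d$, with its weights. Then $\cO=B\otimes\Sym(Z)$, where $B$ has coordinates of degree less than $d$.

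\textbf{Passing to coefficients.} Let $Y$ be any smooth variety with coordinates of degree less than $d$, and write $Y\times Z$ for the result of tensoring its algebra with $\Sym(Z)$. Let $\cI$ be a marked ideal on $Y\times Z$. Call it \emph{prepared} if $Z_w\subseteq D_{d,w}(\cI)$ on $Y\times Z$ for all $w>0$; this condition involves only derivatives along $Z$. Define a marked ideal $\cC$ on $Y$ as follows. Its marks are the positive numbers $a-c$, where $a$ is a mark of $\cI$ and $c$ is the weight of a monomial in $Z$. The ideal $C_b$ is generated by the coefficients of the monomials of weight $c$ in elements of $I_a$, for all $a-c\ge b$.

We claim that, if $\cI$ is prepared, then:
\begin{itemize}
\item every point of the support of $\cI$ has degree $d$ profile at least $\pi$;
\item equality holds exactly at the points that lie over the support of $\cC$ and satisfy $Z_{>0}=0$;
\item at such a point, the optimal center is given by $Z$ together with an optimal system for $\cC$.
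\end{itemize}
The first assertion is Proposition~\ref{prop:unique} with $e_0=d$. For the others, let $\cJ$ be the marked ideal generated by $\cC$ and by each $Z_w$, $w>0$, with mark $w$. A system admissible for $\cJ$ is clearly admissible for $\cI$.

Conversely, suppose a system centered at $x$ is admissible for $\cI$ and has degree $d$ profile at most $\pi$. Let $\cR'$ be its filtration. Proposition~\ref{prop:unique}, with \eqref{eq:shift} and \eqref{eq:tightshift}, shows that the shift of $Z_w$ lies in $\cR'_w$. It also shows that the shift of the ideal of derivatives $\partial^\gamma I_a$ lies in $\cR'_{a-c}$, where $\partial^\gamma$ is taken along coordinates of $Z$ of total weight $c$. By Taylor's formula, the coefficient of $z^\alpha$ in $f$ is
$$\sum_\beta\pm\frac{z^\beta\,\partial^{\alpha+\beta}f}{\alpha!\,\beta!}.$$
So the system is admissible for $\cJ$, and $x$ lies in the support of $\cJ$.

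At any point of that support, the shift of $Z$ and a tight admissible system for $\cC$ together form a tight admissible system for $\cJ$. Its degree $d$ profile is $\pi$. The optimal center for $\cI$ therefore has degree $d$ profile at most $\pi$, and so is admissible for $\cJ$. Hence the two optimal centers coincide. This proves the claim.

\textbf{Following the run.} We construct a run $Y_j$ for the marked ideal $\cC$ on $Y_0=(B,B)$, with three properties. The variety $Y_j\times Z$ is an open part of $X_j$ that contains every point of degree $d$ profile $\pi$. The transform $\cI_j$ is prepared there. Its marked ideal of coefficients is the transform $\cC_j$. These hold for $j=0$, and they are preserved by idle steps.

Consider any other step. Its center has degree $d$ profile $\pi$. By the claim, it is given by $Z$ together with the center of least profile for $\cC_j$. Let $Y_{j+1}$ be the blow-up of the latter center, using the same $m$. Let $\tilde Y\supseteq Y_{j+1}$ be the smooth variety obtained by keeping the common zeros of the $s^{-mw}E_w$. Over $Y_j\times Z$, the variety $X_{j+1}$ is open in $\tilde Y\times Z$, with the new copy of $Z_w$ equal to $s^{-mw}Z_w$. By \eqref{eq:transform}, $\cI_{j+1}$ is prepared on $\tilde Y\times Z$. For $f\in I_a$, the coefficient of a monomial of weight $c$ is divided by $s^{m(a-c)}$. So the new marked ideal of coefficients is $\cC_{j+1}$.

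Now let $x\in X_{j+1}$ have degree $d$ profile $\pi$. By Lemma~\ref{lem:increase}, it lies over $Y_j\times Z$. By the claim, $Z_{>0}$ vanishes at $x$. Since $x$ belongs to $X_{j+1}$, it must lie in $Y_{j+1}\times Z$. This completes the construction.

The run $Y_j$ has infinitely many steps that are not idle, and its coordinates have degree less than $d$. This contradicts the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Give $I$ the mark $1$, and take steps as long as the support is nonempty. By Theorem~\ref{thm:terminate}, we reach a variety $X_r$ on which the transform $I_r$ is the unit ideal. On each $X_j$ we have $IA_j=s_1^{m_1}\cdots s_j^{m_j}I_j$. This proves everything except the statement about primes.

Suppose that $I$ is prime and does not contain $J$. The strict transform
$$\fp_j=A_j\cap I[s_1^{\pm1},\dots,s_j^{\pm1}]$$
is prime, as one sees from leading coefficients. It is the saturation of $I_j$ with respect to $s_1\cdots s_j$. If $J_j\not\subseteq\fp_j$, then Lemma~\ref{lem:nil} gives a point of $X_j$ at which $\fp_j$ vanishes, and so $j<r$. If, in addition, some generator $E_w$ of the next center is not contained in $\fp_j$, then $J_{j+1}\not\subseteq\fp_{j+1}$.

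So there is a $j$ with $J_j\not\subseteq\fp_j$ and $I_j\subseteq\cR_{>0}\subseteq\fp_j$ on $X_j$. On each chart, $\fp_j$ is then the saturation of $\cR_{>0}$ with respect to $s_1\cdots s_j$. The algebra $\cO/\cR_{>0}$ is smooth, so on each connected component this element is either nilpotent or a nonzerodivisor. Hence $\cO/\fp_j$ is a product of some of the components, and it is smooth.
\end{proof}

\begin{rem}
Presenting a weighted blow-up by an extended Rees algebra with a torus action is due to W\l odarczyk \cite{Wlodarczyk}, and Lemma~\ref{lem:increase} adapts the proof that the invariant improves in \cite{ATW,Wlodarczyk}. Giving one group of variables priority over another resembles the relative algorithm of \cite{ATWrel}. Shifting, and differentiating along variables of top degree, come from Draisma's proof \cite{Draisma}.
\end{rem}

\section{A vanishing theorem in Fock space}\label{sec:fock}

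In finite dimensions, a graded complex that is exact away from the origin is exact in large degrees, by the Hilbert basis theorem. We prove a version of this statement by a positivity argument of Bochner--Kodaira type. No traces occur in it, so the estimates do not depend on $\dim V$.

\subsection{Set-up}
Let $A=\Sym(P)$ and $\chi$ be as in Theorem~\ref{thm:fp}, and write $P=\bigoplus_iP_i$ with $P_i$ of multidegree $\delta_i$. The polytope $\Delta=\{\nu\ge0:\sum_i\nu_i\delta_i=\chi\}$ is compact, and we may assume it is nonempty. Choose $t_0>0$ so that $t_0\Delta$ has integral vertices. Then $X=X^\chi$ is the variety $(A,J)$, where $J$ is generated by $A_{t_0\chi}$.

A \emph{free module} is one of the form $A\otimes G$, with $G$ finite and multigraded. Free modules are projective. Maps between them are assumed homogeneous, and their tensor products are taken over $A$. For $a\colon F\to F'$, we obtain a map $\partial a\colon F\to P\otimes F'$ by differentiating the images of the generators. The letter $y$ will denote a multiplication map $A\otimes(A_{t_0\chi})^{\otimes t}\to A$, where $t$ may change from one equation to the next.

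\subsection{Clearing denominators}
The functor $G\otimes-$ has an exact right adjoint $\uHom(G,-)$, which commutes with shifts and localizations of its argument. For $G=V^{\otimes n}$, it sends $M$ to the part of $M(\C^n\oplus V)$ that is multilinear in $\C^n$.

\begin{lem}\label{lem:clear}
Let $a$, $b_i$, $c_i$ be maps between free modules. Suppose that the equation $a=\sum_ib_i\xi_ic_i$ has a solution $(\xi_i)$ on each chart of a cover of $X$. Then, for some $y$, the equation $y\otimes a=\sum_ib_i\xi_i(1\otimes c_i)$ has a solution over $A$.
\end{lem}
\begin{proof}
Write $a\colon A\otimes G\to F'$ and $\xi_i\colon A\otimes G_i\to F'_i$. The right side of the equation defines a map of $A$-modules
$$\bigoplus_i\uHom(G_i,F'_i)\to\uHom(G,F'),$$
and $a$ defines an element of degree zero in its cokernel. Restricting a solution on a chart to $G_i\subseteq\Sh_UG_i$ shows that this element vanishes on the chart. By Lemma~\ref{lem:compact}(b), a power of $J$ kills it. Now lift, using semisimplicity.
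\end{proof}

\subsection{Operator estimates}
For each finite functor $G$ under discussion, fix invariant Hermitian products on the $G[n]$, with different parities and multidegrees orthogonal. These give Hermitian products on every $G(\C^n)$. A fixed map between finite functors then has norm bounded independently of $n$.

Let $k$ be a large integer, and put $\hbar=1/k$. Give $\Sym^N(P)\subseteq P^{\otimes N}$ the induced product, multiplied by $N!\,\hbar^N$. For a free module $F$, let $H_k(F)$ be the part of $F(\C^{n_k})$ of multidegree $k\chi$, where $n_k$ is arbitrary. Constants implied by $O(\cdot)$ will be independent of $k$ and $n_k$. We omit identity maps and permutations of tensor factors from the notation.

\begin{lem}\label{lem:wick}
Every map of free modules has norm $O(1)$ on the spaces $H_k$. If $a$ and $b$ are two such maps, acting on different tensor factors, then
$$b^*a=ab^*+\hbar\,(\partial b)^*(\partial a)+O(\hbar^2).$$
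For each $y$ and $F$, there is a constant $c>0$ such that $yy^*\ge c$ on $H_k(F)$ for all large $k$.
\end{lem}
\begin{proof}
Let $z\colon P\otimes A\to A$ be multiplication. With our normalization, $z^*=\hbar d$, and $zz^*=\hbar N$ on $\Sym^N(P)$. By the half-space condition, $N=O(k)$ on $H_k(F)$. So $z$ has norm $O(1)$. Every map of free modules is a finite sum of composites of $z$ and constant maps, which proves the first statement.

The commutation formula is trivial when $b$ is constant. When $b=z$, it is the Leibniz rule $z^*a=az^*+\hbar\,\partial a$. It passes to sums, and to composites by the product rule for $\partial$.

For the last statement it is enough to take $t=1$. On the summand of $H_k(F)$ involving $\bigotimes_i\Sym^{N_i}(P_i)$, the operator $yy^*$ is bounded below by a positive constant times
$$\sum_{\nu}\prod_i\hbar^{\nu_i}N_i(N_i-1)\cdots(N_i-\nu_i+1),$$
where $\nu$ runs over the lattice points of $t_0\Delta$. As $k\to\infty$, every limit of the vectors $(\hbar N_i)$ lies in $\Delta$, and so dominates a positive multiple of some vertex. The corresponding term has a positive limit. By compactness, the sum is bounded away from zero.
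\end{proof}

\subsection{Exactness in large degrees}

\begin{prop}\label{prop:exact}
Let $I$ be a homogeneous ideal, and let $F_2\xrightarrow{\psi}F_1\xrightarrow{\varphi}F_0$ be a complex of free modules. Suppose that near each point of $X$:
\begin{itemize}
\item the complex is exact;
\item $I$ is the unit ideal, or is generated by a summand of a coordinate system;
\item $\coker\varphi$ is a free module over $\cO/I$.
\end{itemize}
Then the complex is exact in multidegree $k\chi$ for all large $k$.
\end{prop}
\begin{proof}
We first turn the local hypotheses into four global identities. We then apply them to a harmonic vector, obtaining an inequality and an equality that contradict each other.

\textbf{The identities.} By Lemma~\ref{lem:compact}(c), some map $f\colon A\otimes Q\to A$ has image $I$ on $X$. Near any point, we can split $F_0=W\oplus W'$ into free summands with $\im\varphi=IW\oplus W'$. To do so, lift a basis of the cokernel to $W$, and adjust a complementary basis so that it lies in $\im\varphi$.

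In particular, $f\otimes1\colon Q\otimes F_0\to F_0$ factors locally through $\varphi$. The map $y\otimes f$ also has image $I$ on $X$, so we may use it in place of $f$. Lemma~\ref{lem:clear} then gives $\tau\colon Q\otimes F_0\to F_1$ with $\varphi\tau=f\otimes1$. The map $f\otimes1-\tau(1\otimes\varphi)$ sends $Q\otimes F_1$ into $\ker\varphi$, so it factors locally through $\psi$. After multiplying $f$ and $\tau$ by another $y$, we have
\begin{equation}\label{eq:id1}
f\otimes1=\psi\sigma+\tau(1\otimes\varphi)\qquad\text{on }Q\otimes F_1.
\end{equation}

Next, the $W$-component of $\varphi$ factors locally through $f\otimes1$, and the projection onto $W'$ factors locally through $\varphi$. So Lemma~\ref{lem:clear} gives
\begin{equation}\label{eq:id2}
y_1\otimes\varphi=(f\otimes1)\kappa+\varphi\gamma(1\otimes\varphi).
\end{equation}
It follows that $\varphi$ kills $\tau\kappa+\gamma(1\otimes\varphi)-y_1\otimes1$. By local exactness,
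\begin{equation}\label{eq:id3}
y\otimes\big(\tau\kappa+\gamma(1\otimes\varphi)-y_1\otimes1\big)=\psi\sigma'.
\end{equation}

Finally, $\varphi$ identifies $F_1/(\im\psi+IF_1)$ locally with $IW/I^2W\oplus W'/IW'$. In this quotient, $\tau$ is the product of $f$ modulo $I^2$ with the projection onto $W$. Since $I$ is generated by coordinates, $d\colon I/I^2\to P\otimes\cO/I$ is split injective. So this map factors through $\partial f\otimes1$, and we obtain
\begin{equation}\label{eq:id4}
y\otimes\tau=\rho(1\otimes\partial f\otimes1)+\psi\sigma''+(f\otimes1)\beta.
\end{equation}

\textbf{The inequality.} Suppose the homology is nonzero in multidegree $k\chi$ for infinitely many $k$. For suitable $n_k$, there are then unit vectors $u\in H_k(F_1)$ with $\varphi u=0$ and $\psi^*u=0$. Put
$$v=f^*u\in H_k(Q\otimes F_1),\qquad b=\tau^*u\in H_k(Q\otimes F_0).$$
The adjoint of \eqref{eq:id1} gives $v=\varphi^*b$. Lemma~\ref{lem:wick} gives
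$$\varphi v=-\hbar\,(\partial f)^*(\partial\varphi)u+O(\hbar^2).$$
So $\|v\|^2=\langle\varphi v,b\rangle=O(\hbar)$.

Let $T=(\partial f)^*(\partial f)$, and let $C$ bound its norm on $H_k(Q\otimes F_0)$ and $H_k(Q\otimes F_1)$. For a fixed integer $l$, put
$$S=C^{-1}\sum_{i=0}^{l-1}(1-T/C)^i,\qquad\text{so that}\qquad S\ge0\quad\text{and}\quad TS=1-(1-T/C)^l.$$
The operator $S$ commutes with $\varphi$ up to $O(\hbar)$. Therefore
$$0\le\langle Sv,v\rangle=\langle\varphi Sv,b\rangle=\langle S\varphi v,b\rangle+O(\hbar^{3/2})=-\hbar\,\big\langle(\partial\varphi)u,(\partial f)Sb\big\rangle+O(\hbar^{3/2}).$$

Now take the ultraproducts of the Hilbert spaces $H_k(F)$ along a nonprincipal ultrafilter on our set of $k$. We keep the same names for vectors and operators. By Lemma~\ref{lem:wick}, maps acting on different tensor factors now commute with one another's adjoints, and each $yy^*$ is invertible. We have
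$$\varphi u=0,\qquad\psi^*u=0,\qquad f^*u=0,\qquad\varphi^*b=0,$$
and, for every $l$,
\begin{equation}\label{eq:negative}
\mathrm{Re}\,\big\langle(\partial\varphi)u,(\partial f)Sb\big\rangle\le0.
\end{equation}

\textbf{The contradiction.} Put $\tilde u=y_1^*(y_1y_1^*)^{-1}u$, so that $y_1\tilde u=u$ and $\varphi\tilde u=0$. Differentiate \eqref{eq:id2} and apply the result to $\tilde u$. The terms that begin by applying $\varphi$ vanish. So $(\partial\varphi)u$ and $(\partial f)\kappa\tilde u$ differ by vectors in the images of $f$ and $\varphi$. The vector $(\partial f)Sb$ is killed by $f^*$ and by $\varphi^*$. Hence
\begin{equation}\label{eq:pairing}
\big\langle(\partial\varphi)u,(\partial f)Sb\big\rangle=\langle\kappa\tilde u,TSb\rangle.
\end{equation}

Apply the adjoint of \eqref{eq:id4} to $u$, and then apply $(yy^*)^{-1}y$. This shows that $b=(\partial f)^*b'$ for some vector $b'$. By the spectral theorem,
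$$\|TSb-b\|^2\le\|b'\|^2\sup_{0\le\lambda\le C}\lambda(1-\lambda/C)^{2l},$$
which tends to zero as $l\to\infty$. So \eqref{eq:negative} and \eqref{eq:pairing} give $\mathrm{Re}\,\langle\kappa\tilde u,b\rangle\le0$.

On the other hand, apply the adjoint of \eqref{eq:id3} to $u$, cancel the injective operator $y^*$, and pair with $\tilde u$. We find that
$$\langle\kappa\tilde u,b\rangle=\langle y_1\tilde u,u\rangle=1.$$
This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:fp}}\label{sec:fp}

Since $A/I$ is smooth on $X$, the ideal $I$ satisfies the second hypothesis of Proposition~\ref{prop:exact}. Indeed, at a point where $I$ vanishes, lift the image of $I$ in $\fm/\fm^2$ to a subfunctor $N\subseteq I$, and extend it to a coordinate system. The surjection $\cO/(N)\to\cO/I$ then takes a coordinate system to a coordinate system, so it is an isomorphism near the point.

By Lemma~\ref{lem:compact}(c), some finitely generated homogeneous ideal $\fa\subseteq I$ equals $I$ on $X$. Put $M=A/\fa$. We first show that, for large $k$, no nonzero subfunctor of $M_{k\chi}$ is killed by $J$.

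Let $Y$ be a finite sum of tensor powers $V^{\otimes n}$, possibly with parity shifts, that surjects onto $A_{t_0\chi}$. Multiplication gives a map
$$\mu\colon M\to M'=\uHom(Y,M),$$
whose kernel is the submodule killed by $J$. For finite $P'$, the algebra $\Sh_{\C^n}\Sym(P')$ is free over $\Sym(P')$, with finitely many generators of each degree in $\C^n$. This has two consequences. First, $\uHom(Y,-)$ takes free modules to free modules, so $M'$ is finitely presented. Second, $M'$ is free over $\cO/I$ near each point of $X$.

The element $\mu(1)$ is nonzero in the fiber of $M'$ at each point $x\in X(U)$ where $I$ vanishes. To see this, choose a multilinear element of $A_{t_0\chi}$ and $n$ homogeneous vectors of $U$ on which its value at $x$ is nonzero, and specialize the basis of $\C^n$ to those vectors. Hence, near each point, $\mu$ is split injective and its cokernel is free over $\cO/I$.

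Choose presentations $A\otimes Q\to A\to M$ and $F_1'\to F_0'\to M'$ by free modules. The kernel of $F_1'\to F_0'$ is finitely generated near each point, by Schanuel's lemma and the Koszul resolution of $\cO/I$. By Lemma~\ref{lem:compact}(c), some free module $F_2'$ maps onto this kernel on $X$. Lifting $\mu$ to the presentations and taking the cone gives a complex
$$(A\otimes Q)\oplus F_2'\longrightarrow A\oplus F_1'\longrightarrow F_0'.$$
It is exact on $X$, its cokernel is $\coker\mu$, and its homology surjects onto $\ker\mu$. By Proposition~\ref{prop:exact}, there is a $k_0$ such that $(\ker\mu)_{k\chi}=0$ for $k\ge k_0$.

Now suppose that $K=(I/\fa)_{k\chi}$ is nonzero for some $k\ge k_0$. It is a finite functor, so a power of $J$ kills it, by Lemma~\ref{lem:compact}(b). For the largest $t$ with $(A_{t_0\chi})^tK\ne0$, this product is a nonzero subfunctor of $(\ker\mu)_{(k+tt_0)\chi}$, which is impossible. So $I_{k\chi}=\fa_{k\chi}$ for all $k\ge k_0$. Each $I_{k\chi}$ is finite, and we obtain $I_0$ by adding those with $k<k_0$ to $\fa$.

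The last statement of the theorem is the case $r=1$, $\chi=1$. \qed

\end{document}
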